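# A brief encounter between $BP$ and $E_\infty$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Baker showed that there is a connective finite type $p$-local $E_\infty$ ring spectrum which has torsion-free homotopy, receives a rational equivalence from $BP$, and agrees with $BP$ if the latter has an $E_\infty$ structure. We give a short proof, uniform in $p$. An Eilenberg–Mac Lane spectrum has the first two properties. The third follows from two power series calculations in $MU_*BP$, which show directly that $BP$ has no $E_\infty$ structure.

## Introduction

An $E_\infty$ ring spectrum, or commutative $S$-algebra [7], carries power operations, and these limit the spectra that can occur. For many years the main test case was a question of May.

- *Can the Brown–Peterson spectrum $BP$ be made into an $E_\infty$ ring spectrum?*

Basterra and Mandell [3] showed that $BP$ is $E_4$. In the other direction, Hu, Kříž and May [8] ruled out $E_\infty$ morphisms $BP\to MU_{(p)}$. Johnson and Noel [9] for $p\le13$, and Sukarto [17] for all $p$, showed that Quillen's map $MU_{(p)}\to BP$ cannot be $H_\infty$.

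While the question was open, Baker [2] produced a connective finite type $p$-local $E_\infty$ ring spectrum $R$ with three properties.

- The groups $\pi_*R$ have no torsion.
- Some morphism of ring spectra $BP\to R$ is a rational equivalence.
- For any $E_\infty$ structure on $BP$, there is a weak equivalence of $E_\infty$ ring spectra $R\to BP$.

His argument attaches $E_\infty$ cells along homotopy power operations, follows them through the Adams spectral sequence using Toda brackets, and then cones off Moore spectra. Later Lawson [11] for $p=2$ and Senger [16] for odd $p$ answered May's question negatively by evaluating secondary Dyer–Lashof operations. The third property therefore holds vacuously, but quoting this would only move the work into those two papers.

Our purpose is to prove Baker's theorem from classical facts, using no result of [2], [11] or [16]. There are two stages. In Section 1 we write down an $R$ with the first two properties. In Sections 2–4 we prove that the hypothesis of the third is never satisfied. The second stage does not involve $R$, so it also gives [2, theorem 8.3] for Baker's own spectrum, whatever choices are made in building it. We need one primary power operation, no secondary operations and no spectral sequences.

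The closest earlier work is that of Lawson and Senger. From them we take the plan of starting in degree $2(p-1)$ and finding an obstruction on $v_4$. We also borrow their device, based on [9], of computing cobordism operations in a square-zero deformation of the additive formal group law. Expressing Adem relations as a symmetry of a power series follows Bullett and Macdonald [5]. The step we believe to be new is to work in $MU_*BP$ modulo decomposables, where the obstruction is primary and comes down to the leading term of a power series.

All spectra are localised at a fixed prime $p$, and $H=H\mathbb F_p$. Standard facts about $MU$, $BP$ and complex orientations can be found in [1, part II].

## 1. Construction of $R$

**Proposition 1.1.** *There is a connective finite type $E_\infty$ ring spectrum $R$ with torsion-free homotopy, and a morphism of ring spectra $BP\to R$ which is a rational equivalence.*

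*Proof.* Regard
$$\Lambda=\mathbb Z_{(p)}[\ell_1,\ell_2,\dots],\qquad |\ell_i|=2(p^i-1),$$
as a commutative differential graded algebra with zero differential. The derived category of $\mathbb Z_{(p)}$ is symmetric monoidally equivalent to the $\infty$-category of $H\mathbb Z_{(p)}$-modules [13, theorem 7.1.2.13]. So $\Lambda$ determines an $E_\infty$ $H\mathbb Z_{(p)}$-algebra $R$ with $\pi_*R=\Lambda$.

Let $y\in R^2(\mathbb CP^\infty)$ be the ordinary orientation, and define another orientation $x$ by $y=x+\sum_i\ell_ix^{p^i}$. This series is the logarithm of the formal group law of $x$. That law is therefore $p$-typical, and $x$ gives a morphism of ring spectra $BP\to R$. The coefficients of the universal $p$-typical logarithm are polynomial generators of $\mathbb Q\otimes BP_*$, and they map to the $\ell_i$. ∎

## 2. Power operations modulo decomposables

Let $A$ be a connective commutative $MU$-algebra with $A_*=\pi_*A$ concentrated in even degrees. Write its formal group law as
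$$F(x,y)=x+_Fy=\sum a_{ij}x^iy^j,$$
write $[k](t)$ for the $k$-series, and put $\langle p\rangle(t)=[p](t)/t$. Let $I\subset A_*$ be the ideal generated by $p$ and the elements of positive degree. Congruences of power series are taken coefficientwise; for example, $F\equiv x+y \bmod I$.

We use the total power operation of tom Dieck and Quillen,
$$P=P_t\colon A^{2n}(X)\longrightarrow A^{2pn}(X\times BC_p),$$
where the subscript names the Euler class of the standard line bundle on $BC_p$. It has the following standard properties; see [6], [15], [4, chapter VIII] and the Appendix.

**(P1)** $P$ is natural in $X$ and $A$, preserves products and $1$, and satisfies
$$P(a+b)=P(a)+P(b)+\langle p\rangle(t)\sum_{0<k<p}\frac1p\binom pk a^kb^{p-k}.$$

**(P2)** If $x$ is the Euler class of a line bundle, then $P(x)=\prod_{k=0}^{p-1}\bigl(x+_F[k](t)\bigr)$.

**(P3)** For $a\in A_*$, the class $P_sP_t(a)\in A^*(BC_p\times BC_p)$ is fixed by the automorphisms of $C_p\times C_p$. In particular it is fixed by $(s,t)\mapsto(s+_Ft,\,t)$.

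**(P4)** Changing the $MU$-algebra structure on the commutative $S$-algebra $A$ multiplies $P$ on $A^2(X)$ by a class $u\in A^0(BC_p)$ which restricts to $1$ at a point.

We apply $P$ to power series by working over $\mathbb CP^N$ and letting $N$ grow.

*From here to the end of the proof of Theorem 4.1, suppose that the spectrum $BP$ has an $E_\infty$ structure.*

We may assume that the underlying product is the usual one. Indeed, since the homotopy is even, there is a ring spectrum morphism from $BP$ with its usual product to $BP$ with the given one. It is an equivalence because it preserves the unit and $H^*(BP;\mathbb F_p)$ is cyclic over the Steenrod algebra.

Now $E=MU\wedge BP$ is a commutative $MU$-algebra. The ring $E_*$ is polynomial over $MU_*$ on generators of degrees $2(p^i-1)$ for $i\ge1$. We have
$$E^*(BC_p)=E_*[[t]]/([p](t)),\qquad E^*(BC_p\times BC_p)=E_*[[s,t]]/([p](s),[p](t)),\tag{2.1}$$
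and each extra factor $\mathbb CP^\infty$ adjoins a power series variable.

The Postnikov map $BP\to H$ gives a morphism of commutative $MU$-algebras $E\to MU\wedge H$. On homotopy it is the surjection
$$E_*\cong BP_*[b_1,b_2,\dots]\longrightarrow H_*MU=\mathbb F_p[b_1,b_2,\dots],\qquad |b_m|=2m.$$
Let $W_m$ be the degree $2m$ part of $I/I^2$ for $E_*$. Counting generators shows that
$$W_m\xrightarrow{\;\cong\;}\mathbb F_p\{b_m\}\qquad\text{if $m+1$ is not a power of $p$.}\tag{2.2}$$

**Lemma 2.1.** *The coefficients of a class of negative cohomological degree in either ring of (2.1) lie in $I$ and are well defined modulo $I^2$. For such a class $\sum c_et^e\in E^*(BC_p)$,*
$$P_s\Bigl(\sum_e c_et^e\Bigr)\equiv\sum_e P_s(c_e)\,(t^p-s^{p-1}t)^e \mod I^2 .$$

*Proof.* The coefficients have positive degree in $E_*$. The ambiguity consists of multiples of $[p](s)$ and $[p](t)$ by series whose coefficients also have positive degree. Since $[p](t)\equiv0\bmod I$, these multiples vanish modulo $I^2$.

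The correction term in (P1) vanishes modulo $I^2$ on the classes concerned, so the left side is congruent to $\sum P_s(c_e)P_s(t)^e$. Finally $P_s(c_e)\equiv0\bmod I$, and $P_s(t)\equiv t^p-s^{p-1}t\bmod I$ by (P2). ∎

## 3. Two formulae

For $j\ge1$ put
$$m_j=(pj+1)(p-1),\qquad e_j=m_j-p(p-1).$$

### An operation in $H_*MU$

The first formula is a case of Kochman's calculation [10]. We derive it by the usual generating function method; compare [14] and [12].

**Lemma 3.1.** *For $A=MU\wedge H$ we have*
$$P(b_{p-1})\equiv-\sum_{j\ge1}b_{m_j}t^{e_j}\mod I^2 .$$

*Proof.* Let $x$ and $y$ be the orientations coming from $MU$ and $H$. Then $x=y\beta(y)$, where $\beta(y)=1+\sum_{m\ge1} b_my^m$. Let $\tau$ be the ordinary Euler class on $BC_p$, so that $t=\tau\beta(\tau)\equiv\tau \bmod I$. The even part of $A^*(\mathbb CP^\infty\times BC_p)$ is $A_*[[y,\tau]]$. Here $\langle p\rangle(t)=0$, so $P$ is additive.

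Put $G=\prod_{k\in\mathbb F_p}(y+k\tau)=y^p-\tau^{p-1}y$. Applying (P2) to the two orientations and using (P4) gives
$$P(x)=G\prod_{k\in\mathbb F_p}\beta(y+k\tau),\qquad P(y)=uG,$$
where $u\in A_*[[\tau]]$ and $u\equiv1\bmod I$. Apply $P$ to $x=y\beta(y)$, cancel $G$, and reduce modulo $I^2$:
$$1+\sum_{m\ge1}b_m\sum_{k\in\mathbb F_p}(y+k\tau)^m\;\equiv\;u+\sum_{m\ge1}P(b_m)\,G^m .$$

Now take the coefficient of $y^{p-1}$. As $G\equiv-\tau^{p-1}y\bmod y^p$, only $m=p-1$ contributes on the right, and we obtain
$$\tau^{(p-1)^2}P(b_{p-1})\equiv\sum_{m\ge p-1} b_m\binom m{p-1}\tau^{m-p+1}\sum_{k\in\mathbb F_p}k^{m-p+1}.$$
Modulo $p$, the binomial coefficient is $1$ if $m\equiv-1\bmod p$, and $0$ otherwise. The inner sum is $-1$ if $m>p-1$ and $p-1$ divides $m$, and $0$ otherwise. Both are non-zero exactly when $m$ is one of the $m_j$. ∎

### An operation in $MU_*$

Put $q=p^4$ and consider the polynomial
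$$F_0(x,y)=x+y+(x+y)^q-x^q-y^q\in(\mathbb Z/p^2)[x,y].$$
Its non-linear part is divisible by $p$. Hence both bracketings of a triple sum equal $x+y+z+(x+y+z)^q-x^q-y^q-z^q$, and $F_0$ is a formal group law.

Let $\lambda\colon MU_*\to\mathbb Z/p^2$ classify $F_0$, and extend $\lambda$ to $E_*$ by sending the additional polynomial generators to $0$. Since the $a_{ij}$ generate $MU_*$,
$$\lambda(I)\subseteq(p),\qquad\lambda(I^2)=0,\qquad\lambda(E_{2m})=0\ \text{ unless } m=0\text{ or }m=q-1 .$$

Thus $\lambda$ turns a homogeneous power series in $t$ into a polynomial, in which we may set $t=1$. Induction on $k$ shows that $[k](t)$ then becomes $k^q$, since $a^q \bmod p^2$ depends only on $a\bmod p$. In particular $[p](t)$ and $\langle p\rangle(t)$ become $0$. By (P1), the formula
$$\theta(a)=\lambda(P_t(a))\big|_{t=1}\qquad(a\text{ homogeneous})$$
defines a ring homomorphism $\theta\colon E_*\to\mathbb Z/p^2$. It satisfies $\theta(I)\subseteq(p)$, so $\theta(I^2)=0$. For degree reasons,
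$$\lambda(P_s(a))=\theta(a)\,s^{\,q-1-pm}\qquad(a\in E_{2m},\ m>0),\tag{3.1}$$
with $\theta(a)=0$ if the exponent is negative.

**Lemma 3.2.** *The homomorphism $\theta$ is non-zero on $W_{m_2}$.*

*Proof.* Apply $P$ to the Euler class $\sum a_{ij}x^iy^j$ of the tensor product bundle on $\mathbb CP^\infty\times\mathbb CP^\infty$. Then apply $\lambda$ and set $t=1$. By (P1) and (P2),
$$\sum\theta(a_{ij})\,g(x)^ig(y)^j=g(F_0(x,y)),\qquad\text{where } g(x)=\prod_{k=0}^{p-1}F_0(x,k^q).$$

Work modulo terms of total degree at least $p^3$. Since $p^2$ divides $\binom qi$ unless $p^3$ divides $i$, the non-linear part of $F_0(x,y)$ is divisible by $x^{p^3}$. Hence
$$g(x)\equiv\prod_{k=0}^{p-1}(x+k^q)=x^p+(-1)^px .$$
For odd $p$, the last equality holds because the non-zero $k^q$ are the $(p-1)$-st roots of unity in $\mathbb Z/p^2$. It follows that
$$g(F_0(x,y))\equiv g(x)+g(y)+\sum_{0<k<p}\binom pkx^ky^{p-k}.$$
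The series $g$ has a compositional inverse $h$, and $h(X)\equiv-(X+X^p+X^{p^2})$ modulo $p$ in our range. Substituting $x=h(X)$ and $y=h(Y)$ gives
$$\sum\theta(a_{ij})X^iY^j\equiv X+Y+\sum_{0<k<p}\binom pk h(X)^kh(Y)^{p-k}.$$

Consider the monomial $X^{p^2}Y^{p(p-1)}$, of degree $2p^2-p<p^3$. The only way to write $p(p-1)$ as a sum of fewer than $p$ powers of $p$ is as $p-1$ copies of $p$. So only $k=1$ contributes, and
$$\theta(a_{p^2,\,p(p-1)})=(-1)^p\,p\neq0.$$
This element of $MU_*$ has degree $2(2p^2-p-1)=2m_2$. ∎

## 4. The comparison with $BP$

**Theorem 4.1.** *The spectrum $BP$ has no $E_\infty$ structure.*

*Proof.* Suppose that it has one. Choose $z\in E_{2(p-1)}$ mapping to $b_{p-1}\in H_*MU$, and write
$$P_t(z)=\sum_{e\ge0} c_et^e,\qquad c_e\in E_{2m}\ \text{ for } m=e+p(p-1).$$

We claim that $c_e\in I^2$ unless $m$ is one of the $m_j$. If $m+1$ is not a power of $p$, this follows from Lemma 3.1 and (2.2). If $m+1=p^i$, then $i\ge2$ and $m=m_j$ for $j=1+p+\dots+p^{i-2}$, so there is nothing to prove.

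Write $\theta(c_{e_j})=p\gamma_j$ with $\gamma_j\in\mathbb F_p$. Only finitely many $\gamma_j$ are non-zero. Since $m_2+1=p(2p-1)$ is not a power of $p$, Lemma 3.1 and (2.2) show that $c_{e_2}$ spans $W_{m_2}$. By Lemma 3.2,
$$\gamma_2\ne0 .$$

Now apply $\lambda$ to $P_sP_t(z)$ and divide by $p$. By Lemma 2.1 and (3.1), the result is the polynomial
$$\Psi(s,t)=\sum_{j\ge1}\gamma_j\,s^{\,q-1-pm_j}(t^p-s^{p-1}t)^{e_j}=\sum_{j\ge1}\gamma_j\,\delta^{e_j}s^{N_j}\in\mathbb F_p[s,t],$$
where
$$\delta=st^p-s^pt,\qquad N_j=q-1-pm_j-e_j=p^4-p-p(p^2-1)j .$$
The coefficients of $P_sP_t(z)$ lie in $I$, and $F$ is additive modulo $I$. So (P3) gives $\Psi(s+t,t)=\Psi(s,t)$. As $\delta$ is also fixed by $s\mapsto s+t$, in $\mathbb F_p(s)[[t]]$ we have
$$\sum_{j\ge1}\gamma_j\,\delta^{e_j}\bigl((s+t)^{N_j}-s^{N_j}\bigr)=0.\tag{4.1}$$

We compare orders of vanishing in $t$. The order of $\delta$ is $1$. For a non-zero integer $N$, the order of $(s+t)^N-s^N$ is the largest power of $p$ dividing $N$.

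- For $j=2$ we have $N_2=p(p^3-2p^2+1)$ and $\gamma_2\ne0$. This term has order exactly $e_2+p=p^2+p-1$.
- For $j=1$ we have $N_1=p^3(p-1)$. This term has order at least $e_1+p^3=p^3+p-1$.
- For $j\ge3$ we have $p\mid N_j$. These terms have order at least $e_j+p>e_2+p$.

Nothing can cancel the leading coefficient of the term with $j=2$, which contradicts (4.1). ∎

**Theorem 4.2** (Baker). *For every prime $p$ there is a connective finite type $p$-local $E_\infty$ ring spectrum $R$ with the three properties listed in the Introduction.*

*Proof.* Proposition 1.1 provides $R$ with the first two properties, and Theorem 4.1 gives the third. ∎

For $p=2$, the relation extracted from (4.1) corresponds to the Adem relation for $Q^{20}Q^8$ which underlies Lawson's secondary operation. We have not recovered the bounds of [11, 16] on the $n$ for which $BP$ can be $E_n$. On the other hand, the proof of Theorem 4.1 uses only (P1)–(P4) and the maps $MU\to E\to MU\wedge H$, which are available for $H_\infty$ ring spectra [4], [9, section 3]. So it also shows that $BP$ has no $H_\infty$ structure. We do not know of an earlier proof of this.

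## Appendix. Recollections on the total power operation

Let $\Gamma\le\Sigma_k$ have complex permutation representation $V$. A class $a\in A^{2n}(X)$ is a map $\Sigma^{-2n}X_+\to A$. Its extended power, restricted along the diagonal of $X$, gives a map $X_+\wedge B\Gamma^{-nV}\to A$. The Thom isomorphism turns this into a class $P_\Gamma(a)\in A^{2kn}(X\times B\Gamma)$, and $P=P_{C_p}$. The $MU$-algebra structure enters only through the Thom class. Two Thom classes for $V$ differ by a unit which restricts to $1$ at a point, and this is (P4).

These operations form an $H_\infty^2$ structure on $A$ [4, chapter VIII], [9, section 3]. Consequently $P_sP_t(a)$ is the restriction of $P_{\Sigma_{p^2}}(a)$ along the regular embedding $C_p\times C_p\to\Sigma_{p^2}$. Every automorphism of $C_p\times C_p$ is induced by a conjugation in $\Sigma_{p^2}$, and conjugations act trivially on cohomology. This is (P3).

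For (2.1), note that $[p](s)$ is non-zero in the domain $(E_*/p)[[s]]$, so $E_*[[s]]/([p](s))$ is torsion-free. The series $[p](t)=pt+\cdots$ is therefore a non-zero-divisor over this ring, as it is over $E_*$. The Gysin sequence of the circle bundle $BC_p\to\mathbb CP^\infty$, used once for each factor, gives the stated rings.

## References

1. J. F. Adams, *Stable Homotopy and Generalised Homology*, University of Chicago Press, 1974.
2. A. Baker, *$BP$: Close encounters of the $E_\infty$ kind*, J. Homotopy Relat. Struct. 9 (2014); arXiv:1204.4878.
3. M. Basterra and M. A. Mandell, *The multiplication on $BP$*, J. Topology 6 (2013), 285–310.
4. R. R. Bruner, J. P. May, J. E. McClure and M. Steinberger, *$H_\infty$ Ring Spectra and their Applications*, Lecture Notes in Math. 1176, Springer, 1986.
5. S. R. Bullett and I. G. Macdonald, *On the Adem relations*, Topology 21 (1982), 329–332.
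6. T. tom Dieck, *Steenrod-Operationen in Kobordismen-Theorien*, Math. Z. 107 (1968), 380–401.
7. A. D. Elmendorf, I. Kříž, M. A. Mandell and J. P. May, *Rings, Modules, and Algebras in Stable Homotopy Theory*, Amer. Math. Soc., 1997.
8. P. Hu, I. Kříž and J. P. May, *Cores of spaces, spectra, and $E_\infty$ ring spectra*, Homology Homotopy Appl. 3 (2001), 341–354.
9. N. Johnson and J. Noel, *For complex orientations preserving power operations, $p$-typicality is atypical*, Topology Appl. 157 (2010); arXiv:0910.3187.
10. S. O. Kochman, *Homology of the classical groups over the Dyer–Lashof algebra*, Trans. Amer. Math. Soc. 185 (1973), 83–136.
11. T. Lawson, *Secondary power operations and the Brown–Peterson spectrum at the prime 2*, Ann. of Math. 188 (2018); arXiv:1703.00935.
12. C. Li, *Level structures and cyclic power operations on the homology of $\mathbb E_\infty$ spaces*, arXiv:2607.18670.
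13. J. Lurie, *Higher Algebra*, 2017.
14. S. Priddy, *Dyer–Lashof operations for the classifying spaces of certain matrix groups*, Quart. J. Math. Oxford 26 (1975), 179–193.
15. D. Quillen, *Elementary proofs of some results of cobordism theory using Steenrod operations*, Adv. Math. 7 (1971), 29–56.
16. A. Senger, *The Brown–Peterson spectrum is not $\mathbb E_{2(p^2+2)}$ at odd primes*, arXiv:1710.09822.
17. E. Sukarto, *Highly structured complex orientations are atypically $p$-typical*, arXiv:2612.10553.
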